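\documentclass{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\eps{\varepsilon}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\wh}[1]{\widehat{#1}}
\newcommand{\wt}[1]{\widetilde{#1}}
\newcommand{\qtq}[1]{\quad\text{#1}\quad}
\let\Re\undefined\DeclareMathOperator{\Re}{Re}
\let\Im\undefined\DeclareMathOperator{\Im}{Im}
\DeclareMathOperator{\Dom}{Dom}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\slim}{s-lim}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}

\title[CCM in the full scaling-critical space]{Continuum Calogero--Moser models\\ in the full scaling-critical space}
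\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the continuum Calogero--Moser models are well-posed in $L^2(\R)$, with no Hardy-space or smallness assumption. Defocusing solutions are global and scatter, as do focusing solutions of mass less than $2\pi$. For focusing data of arbitrary mass, we identify the lifespan, prove soliton resolution at its end, and show that generic solutions are global. We also obtain large-data well-posedness in $L^2(\R)$ for the intermediate nonlinear Schr\"odinger equation.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the initial-value problem on the line for the continuum Calogero--Moser equations
\begin{equation}\label{CCM}\tag{CCM}
i\partial_t q=-q''+2i\sigma\, q\,C_+\bigl(|q|^2\bigr)'.
\end{equation}
Here $q$ is complex-valued and $C_+$ is the projection onto positive frequencies. The equation is focusing if $\sigma=1$ and defocusing if $\sigma=-1$. The defocusing model describes packets of internal waves \cite{Pel}. The focusing model is a continuum limit of the Calogero--Moser particle system \cite{ABW}; its analysis was begun by G\'erard and Lenzmann \cite{GL}.

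The mass $M(q)=\int|q|^2\,dx$ is conserved and is invariant under the scaling symmetry of \eqref{CCM}, so $L^2(\R)$ is the critical space. The focusing equation has the stationary solitons
\[
\mc Q:=\Bigl\{\tfrac{e^{i\gamma}\sqrt{2\ell}}{x-a+i\ell}:\ \ell>0,\ a,\gamma\in\R\Bigr\},
\]
of width $\ell$, center $a$, and mass $2\pi$. We set $M_*=2\pi$ if $\sigma=1$ and $M_*=\infty$ if $\sigma=-1$, and we write $B_M=\{q\in L^2(\R):M(q)<M\}$.

Killip, Laurens, and Vi\c{s}an \cite{KLV} proved global well-posedness for data with $M(q)<M_*$ that are \emph{chiral}, that is, belong to the Hardy space $L^2_+=C_+L^2$. The constant $2\pi$ cannot be raised: Hogan and Kowalski \cite{HK} found norm growth just above it, and Kim, Kim, and Kwon \cite{KKK} found finite-time blowup. For chiral data, Chen \cite{Chen} proved scattering in the defocusing case, and Killip, Laurens, Murphy, and Vi\c{s}an \cite{KLMV} proved dispersive decay at small mass.

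Chirality plays no part in the physical derivation \cite{Pel}, but it is built into the explicit formula of \cite{KLV}. Without it, the strongest results we know are global well-posedness and scattering for \emph{small} $L^2$ data, due to Hadama \cite{Had}, and local well-posedness in $H^s$ for $s>0$, due to Chapouto, Forlano, and Laurens \cite{CFL2}. Our first theorem requires neither chirality nor smallness.

\begin{theorem}[Below the threshold]\label{t:sub}
Fix $M<M_*$. Smooth solutions of \eqref{CCM} with data in $B_M$ are global, and the data-to-solution map extends uniquely to a continuous map $B_M\to C_b(\R;L^2)$. Any two of the resulting solutions satisfy
\begin{equation}\label{Lip}
\|q-\wt q\|_{L^\infty_tL^2_x\cap L^6_{t,x}(\R\times\R)}\lesssim_M\|q^0-\wt q^{\,0}\|_{L^2}.
\end{equation}
If $q^0\in L^1$, then $\|q(t)\|_{L^\infty}\lesssim_M|t|^{-1/2}\|q^0\|_{L^1}$. Every solution scatters: there are $q^\pm\in L^2$ with $\|q(t)-e^{it\Delta}q^\pm\|_{L^2}\to0$ as $t\to\pm\infty$. The maps $q^0\mapsto q^\pm$ are bi-Lipschitz bijections of $B_M$.
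\end{theorem}

As in \cite{KLV}, an $L^2$ solution means a limit of smooth solutions; we do not address unconditional uniqueness. Applying \eqref{Lip} to a solution and its translate gives
\begin{equation}\label{transl}
\|q(t,\cdot+y)-q(t)\|_{L^2}\lesssim_M\|q^0(\cdot+y)-q^0\|_{L^2}\qtq{for all}t,y\in\R.
\end{equation}
Thus equicontinuous subsets of $B_M$ have equicontinuous orbits, and $H^s$ norms remain bounded for $0\le s\le1$.

Our estimates are strong enough to reach the finite-depth model, namely, the intermediate nonlinear Schr\"odinger equation
\begin{equation}\label{INLS}\tag{INLS}
i\partial_t q=-q''+i\sigma\, q\,(1+i\mc T_h)\bigl(|q|^2\bigr)'+\gamma|q|^2q.
\end{equation}
Here $\gamma\in\R$, $0<h\le\infty$, and $\mc T_h$ is the Fourier multiplier with symbol $-i\coth(h\xi)$. One recovers \eqref{CCM} when $h=\infty$ and $\gamma=0$.

\begin{theorem}[Finite depth]\label{t:INLS}
Equation \eqref{INLS} is locally well-posed in $L^2(\R)$ for all data, with a locally Lipschitz data-to-solution map. It is globally well-posed in $B_M$ for every $M<M_*$. There, \eqref{Lip} and \eqref{transl} hold on each bounded time interval, with constants that also depend on that interval and on $h$ and $\gamma$.
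\end{theorem}

This was known for small data \cite{Had}. It confirms the conjecture of \cite{CFL2} that the defocusing flow preserves equicontinuity at every mass. It also shows that the corresponding threshold for the non-chiral focusing \eqref{CCM} is $2\pi$, which was left open there.

We turn to the focusing \eqref{CCM} with no restriction on the mass. The dynamics is governed by the Lax operator
\[
L_q=-i\partial-\sigma qC_+\ol q,
\]
acting on all of $L^2(\R)$. For $q\in L^2$, we will realize $L_q$ and $x+2tL_q$ as self-adjoint operators. Let $N(t,q)$ be the number of eigenvalues of $x+2tL_q$, let $N(\pm\infty,q)$ be the number of eigenvalues of $L_q$, and put
\[
T(q):=\inf\{t\in(0,\infty):N(t,q)\ge1\},\qquad\inf\varnothing=\infty.
\]

\begin{theorem}[Arbitrary mass]\label{t:large}
Let $\sigma=1$. There is a unique jointly continuous map $(t,q)\mapsto S(t)q$ from $\R\times L^2$ to $L^2$ with its weak topology that agrees with all smooth solutions throughout their lifespans. It preserves $L^2_+$ and satisfies
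\begin{equation}\label{mass}
M\bigl(S(t)q\bigr)=M(q)-2\pi N(t,q).
\end{equation}
Moreover, the following hold.
\begin{enumerate}
\item[(i)] The set $\{N=0\}$ is open in $\R\times L^2$, and $S$ is norm continuous on it. We have $T(q)>0$. For each $T<T(q)$, the map $S$ is Lipschitz from a neighborhood of $q$ into $C([0,T];L^2)\cap L^6_{t,x}$.
\item[(ii)] If $q\in H^\infty$, then $[0,T(q))$ is the maximal forward lifespan of the smooth solution. If $q\in L^2$ and $T(q)<\infty$, then $S(t)q$ has no limit in norm as $t\uparrow T(q)$.
\item[(iii)] If $M(q)=2\pi$, then $N(t,q)=0$ for all $t\in\R$, unless $q=e^{-i(x-a)^2/4t_0}Q$ for some $Q\in\mc Q$, $a\in\R$, and $t_0\ne0$. No such function is chiral. In particular, \eqref{CCM} is globally well-posed on $\{q\in L^2_+:M(q)\le2\pi\}$.
\end{enumerate}
\end{theorem}

Global existence at mass $2\pi$ was known for chiral $H^1$ data \cite{GL}. Above that mass, blowup turns out to be exceptional.

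\begin{theorem}[Generic global existence]\label{t:gen}
The set of $q\in L^2$ with $N(t,q)=0$ for all $t\in[-\infty,\infty]$ is open and dense. The corresponding solutions are global and scatter in both time directions. In $L^2_+$, the data of global solutions form a dense $G_\delta$ set.
\end{theorem}

We also describe how every solution behaves at the end of its lifespan.

\begin{theorem}[Soliton resolution]\label{t:res}
Let $\sigma=1$ and $q^0\in L^2$. Write $q(t)=S(t)q^0$, $T=T(q^0)$, and $N=N(T,q^0)$. There are $Q_1(t),\dots,Q_N(t)\in\mc Q$, with widths $\ell_j(t)$ and centers $a_j(t)$, such that the following hold as $t\uparrow T$.
\begin{enumerate}
\item[(i)] If $T<\infty$ and $x_1<\dots<x_N$ are the eigenvalues of $x+2TL_{q^0}$, then
\[
\Bigl\|q(t)-S(T)q^0-\sum_jQ_j(t)\Bigr\|_{L^2}\to0,\qquad\ell_j(t)\to0,\qquad a_j(t)\to x_j.
\]
\item[(ii)] If $T=\infty$ and $\lambda_1<\dots<\lambda_N$ are the eigenvalues of $L_{q^0}$, then there is $q^+\in L^2$ such that
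\[
\Bigl\|q(t)-e^{it\Delta}q^+-\sum_je^{i\lambda_jx}Q_j(t)\Bigr\|_{L^2}\to0,\qquad\frac{\ell_j(t)}t\to0,\qquad\frac{a_j(t)}{t}\to2\lambda_j.
\]
\end{enumerate}
\end{theorem}

Kim and Kwon \cite{KK} proved soliton resolution for blowup solutions in $H^1$ and for global solutions in $H^{1,1}$, with sharper bounds on the widths in those classes. Tian and Zhang \cite{TZ} treat chiral $L^2$ data. They give a large-mass local theory, and they obtain soliton resolution with quantized mass loss under additional spectral and rigidity hypotheses. Theorem~\ref{t:res} needs no such hypotheses. On the torus, Chen and Lenzmann \cite{CL} identified a resonance condition for blowup, and proved its instability, for a class of finite-gap data.

All of these theorems rest on a new explicit formula.

\begin{theorem}[Explicit formula]\label{t:EF}
Let $q^0\in L^2$ and $t>0$, and set $v_{t,x}(y)=e^{i(x-y)^2/4t}q^0(y)$. For all but $N(t,q^0)$ values of $x$, there is a unique bounded function $n_{t,x}(y)$ with $L_{v_{t,x}}n_{t,x}=0$ and $n_{t,x}(+\infty)=1$. For either sign of $\sigma$, the flow of \eqref{CCM} is given by
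\begin{equation}\label{EF}
[S(t)q^0](x)=\frac1{\sqrt{4\pi it}}\int e^{i(x-y)^2/4t}\,\ol{n_{t,x}(y)}\,q^0(y)\,dy.
\end{equation}
If $q^0\notin L^1$, the integral is the $L^2_x$ limit of the integrals over $|y|<r$.
\end{theorem}

\subsection*{Overview of the proofs}
Section~\ref{S:2} develops the spectral theory of $L_q$ on $L^2(\R)$. For chiral potentials, Jost solutions and the distorted Fourier transform were constructed by Frank and Read \cite{FR}, and the identity \eqref{quant} for eigenfunctions is due to \cite{GL}. Our main new tool is a differential identity for the Poisson extension of $|\psi|^2$, where $\psi$ solves the Lax equation $L_v\psi=F$. It bounds Jost solutions in terms of the mass alone, all the way up to $M_*$.

Section~\ref{S:3} proves the explicit formula. Following \cite{KLV}, which builds on G\'erard's work \cite{Ger}, we show that the Lax propagator conjugates $x$ to $x+2tL_{q^0}$. In \cite{KLV}, the propagator is then identified through its action on constants, which requires chirality. We use instead that it acts like the free propagator at large negative frequencies. This identifies it in terms of a wave operator.

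In Section~\ref{S:4}, we use that $n_{t,x}$ has bounded variation. Consequently, \eqref{EF} is dominated by a maximal function of the \emph{linear} flow, to which the theorems of Carleson--Hunt and Christ--Kiselev apply. A pointwise bound on a nonlinear Fourier transform plays a similar role in the work of Nachman, Regev, and Tataru \cite{NRT} on the Davey--Stewartson equation.

Section~\ref{S:5} shows that potentials with a zero eigenvalue have codimension three. Blowup requires a two-parameter family to meet this set, so it can be removed by a perturbation. Section~\ref{S:6} proves soliton resolution by a compactness argument. Section~\ref{S:7} treats \eqref{INLS} as a perturbation of the nonlinear flow $S$.

\subsection{Notation}
We write $\langle f,g\rangle=\int\ol fg$, $\|f\|=\|f\|_{L^2}$, $D=-i\partial$, and $C_-=1-C_+$. The Fourier transform $\mc Ff=\wh f$ is unitary. Functions act as multiplication operators, so that $qC_+\ol q\,f=qC_+(\ol qf)$. Let $\mc M_t$ be multiplication by $e^{ix^2/4t}$, with $\mc M_\infty=1$. For $t>0$, let $\mc D_tf(x)=(2it)^{-1/2}f(x/2t)$. Then
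\begin{equation}\label{Dollard}
e^{it\Delta}=\mc M_t\mc D_t\mc F\mc M_t\qtq{and}e^{-it\Delta}xe^{it\Delta}=x+2tD=2t\,\mc M_t^*D\mc M_t.
\end{equation}
For $0<T\le\infty$, let $Y_T$ be the space of bounded continuous $L^2$-valued functions on $[0,T]\cap\R$ that lie in $L^6_{t,x}$, with norm $\sup_t\|q(t)\|+\|q\|_{L^6_{t,x}}$.

The map $\Theta f(x)=\ol{f(-x)}$ commutes with $D$ and $C_+$. If $q(t)$ solves \eqref{CCM} or \eqref{INLS}, then so does $\Theta q(-t)$. Likewise, $N(-t,q)=N(t,\Theta q)$. We therefore work with $t\ge0$ and set $S(-t)=\Theta S(t)\Theta$.

A \emph{smooth} solution is one that is continuous in time with values in $H^\infty(\R)$. From the subcritical local theory \cite{dMP,CFL1,CFL2} we use only the following. Each $q^0\in H^\infty$ generates a unique maximal smooth solution of \eqref{CCM} or \eqref{INLS}. This solution conserves mass and continues for as long as its $H^1$ norm stays bounded.

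\section{The Lax operator}\label{S:2}

Let $\mc W$ be the space of absolutely continuous functions with norm $\|\psi\|_{L^\infty}+\|\psi'\|_{L^1}$. Its elements have limits at $\pm\infty$. For $v\in L^2$, the operator $V_v:=vC_+\ol v$ maps $L^\infty$ to $L^1$ with norm at most $M(v)$. Thus $L_v=D-\sigma V_v$ maps $\mc W$ to $L^1$, and every bounded solution of $L_v\psi=0$ lies in $\mc W$. Integration by parts gives
\begin{equation}\label{Green}
\langle\phi,L_v\psi\rangle-\langle L_v\phi,\psi\rangle=-i\,\ol\phi\psi\Big|_{-\infty}^{+\infty}\qtq{for}\phi,\psi\in\mc W.
\end{equation}
In particular, $L_v\psi=0$ implies $|\psi(-\infty)|=|\psi(+\infty)|$.

By Helly's selection theorem and dominated convergence, $\{\ol v\psi:\|\psi\|_{\mc W}\le1\}$ is precompact in $L^2$. Hence $V_v:\mc W\to L^1$ is compact. For the same reason, if $v_k\to v$ in $L^2$ and orthogonal projections $\Pi_k$ converge strongly to $\Pi$, then
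\begin{equation}\label{normconv}
\|v_k\Pi_k\ol v_k-v\Pi\ol v\|_{\mc W\to L^1}\to0.
\end{equation}

The operator
\[
J_v:\mc W\to L^1\times\C,\qquad J_v\psi=\bigl(L_v\psi,\psi(+\infty)\bigr),
\]
is a compact perturbation of the isomorphism $J_0$, so it is Fredholm of index zero.

\begin{definition}
We call $v$ \emph{regular} if $J_v$ is invertible, and \emph{singular} otherwise. We write $\Gamma(v)=\|J_v^{-1}\|\in(0,\infty]$. For regular $v$, the \emph{Jost function} is $n_v=J_v^{-1}(0,1)$.
\end{definition}

The regular potentials form an open set, on which $\Gamma(v)$ and $n_v$ are continuous. Both are unchanged when $v$ is multiplied by a unimodular constant.

\begin{lemma}\label{L:Poisson}
Let $v\in L^2$, $\psi\in\mc W$, $h=\ol v\psi$, and $\eps=2\|\psi\|_{L^\infty}\|L_v\psi\|_{L^1}$. For $y>0$, set
\[
p(y)=\frac1\pi\int\frac{y|\psi(x)|^2}{x^2+y^2}\,dx,\quad\alpha(y)=\int\frac{x\,h(x)}{x^2+y^2}\,dx,\quad\beta(y)=\int\frac{y\,h(x)}{x^2+y^2}\,dx.
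\]
There is a function $\wt p$ with $p\le\wt p\le p+2\eps$ and $\wt p(\infty)=|\psi(+\infty)|^2+\eps$ such that
\begin{equation}\label{ODE}
\wt p\,'(y)=\frac{\sigma}{2\pi^2}\bigl(|\alpha(y)|^2-|\beta(y)|^2\bigr).
\end{equation}
\end{lemma}

\begin{proof}
Put $F=L_v\psi$ and $G=\ol{C_-h}\cdot C_+h=C_+\ol h\cdot C_+h$. As $\psi'=iF+i\sigma vC_+h$,
\[
(|\psi|^2)'=2\Re(i\ol\psi F)+2\sigma\Re(iG).
\]
Let $\rho(x)=|\psi(x)|^2+\eps+2\int_x^\infty\Re(i\ol\psi F)$. Then $|\psi|^2\le\rho\le|\psi|^2+2\eps$ and $\rho'=2\sigma\Re(iG)$. Since $\int G=0$, we have $\rho(\pm\infty)=|\psi(+\infty)|^2+\eps$.

Let $\wt p(y)$ be the Poisson integral of $\rho$ at $iy$. We use $\partial_y\frac y{x^2+y^2}=-\partial_x\frac x{x^2+y^2}$ and then Cauchy's formula for $G$, which lies in the Hardy space $L^1_+$. This gives
\[
\wt p\,'(y)=\frac1\pi\int\frac{x\,\rho'(x)}{x^2+y^2}\,dx=-2\sigma\Re G(iy).
\]
Finally, $G(iy)=(2\pi i)^{-2}(\ol\alpha+i\ol\beta)(\alpha+i\beta)$, whose real part is $(|\beta|^2-|\alpha|^2)/4\pi^2$.
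\end{proof}

\begin{proposition}[Uniform invertibility]\label{P:unif}
If $M(v)\le M<M_*$, then $v$ is regular and $\Gamma(v)\lesssim_M1$.
\end{proposition}

\begin{proof}
Let $\psi\in\mc W$ and keep the notation of Lemma~\ref{L:Poisson}. Put $\theta=M/2\pi$ if $\sigma=1$ and $\theta=0$ if $\sigma=-1$. Let $\delta=(1-\theta)/2$ and
\[
a(y)=\int|v(x)|^2\min\bigl(\tfrac{|x|}y,\tfrac y{|x|}\bigr)^\delta dx,\qtq{so that}\int_0^\infty a(y)\,\frac{dy}y=\frac2\delta M(v).
\]
We apply Cauchy--Schwarz with this weight, decompose dyadically in $|x|/y$, and use $\int_{|x|\le s}|\psi|^2\le2\pi s\,p(s)$. This yields
\begin{align}
|\alpha(y)|^2&\lesssim\frac{a(y)}y\sum_{j\ge0}2^{-j(1-\delta)}p(2^jy),\label{alpha}\\
|\beta(y)|^2&\lesssim\frac{a(y)}y\sum_{j\ge0}2^{-j(1-\delta)}p(2^{-j}y).\label{beta}
\end{align}
We claim that $p^*(y):=\sup_{s\ge y}\wt p(s)$ satisfies
\begin{equation}\label{Gron}
-\wt p\,'(y)\lesssim_M\frac{a(y)}y\,p^*(y).
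\end{equation}
When $\sigma=-1$, this follows from \eqref{ODE} and \eqref{alpha}.

When $\sigma=1$, the unweighted Cauchy--Schwarz inequality gives
\begin{equation}\label{CS}
|\beta(y)|^2\le M(v)\,\pi p(y)/y.
\end{equation}
By \eqref{ODE}, it follows that $-\wt p\,'\le\theta\wt p/y$. Thus $y^\theta\wt p(y)$ is nondecreasing, and so $p(2^{-j}y)\le2^{j\theta}\wt p(y)$. Since $\delta+\theta<1$, the sum in \eqref{beta} is $O_M(\wt p(y))$, and \eqref{Gron} follows.

Integrating \eqref{Gron} from infinity and applying Gronwall's inequality, we find
\[
|\psi(0)|^2\le p^*(0+)\lesssim_M|\psi(+\infty)|^2+\|\psi\|_{L^\infty}\|L_v\psi\|_{L^1}.
\]
By translation invariance, the same bound holds at every point. Hence $\|\psi\|_{L^\infty}\lesssim_M\|J_v\psi\|$. Since $\|\psi'\|_{L^1}\le\|L_v\psi\|_{L^1}+M\|\psi\|_{L^\infty}$ and $J_v$ has index zero, the result follows.
\end{proof}

Singular potentials thus occur only in the focusing case. The next lemma is the whole-line counterpart of results in \cite{FR,GL}.

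\begin{lemma}\label{L:zero}
Let $\sigma=1$ and $J_v\psi=0$. Then $\psi\in L^2$ and
\begin{equation}\label{quant}
|\langle v,\psi\rangle|^2=2\pi\|\psi\|^2.
\end{equation}
In particular, $\ker J_v$ has dimension at most one.
\end{lemma}

\begin{proof}
By \eqref{Green}, $\psi(\pm\infty)=0$, and so $|\psi(x)|\le\int_{|z|\ge|x|}|v||C_+h|\,dz$. Let $w=\min(\langle x\rangle^{1/4},k)$. The weights $w^2$ satisfy the $A_2$ condition uniformly in $k$, so $C_+$ is uniformly bounded on $L^2(w^2dx)$; see \cite{HMW}. For $|x|\ge r$, this gives
\[
w(x)|\psi(x)|\lesssim\|v\|_{L^2(|z|\ge r)}\|v\|\,\|w\psi\|_{L^\infty}.
\]
Fixing $r$ large and sending $k\to\infty$, we obtain $|\psi|\lesssim\langle x\rangle^{-1/4}$. Hence $p(y)\lesssim y^{-1/2}$.

Next, choose $r$ with $\int_{|x|>r}|v|^2\le\pi/4$. The region $|x|\le r$ contributes $O(1/y)$ to $\beta(y)$, and we estimate the rest as in \eqref{CS}. Since $\eps=0$, \eqref{ODE} gives
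\[
-p'(y)\le Cy^{-2}+\tfrac1{4y}\,p(y),\qtq{that is,}(y^{1/4}p)'\ge-Cy^{-7/4}.
\]
As $y^{1/4}p(y)\to0$, integration from infinity shows that $yp(y)$ is bounded. By monotone convergence, $\psi\in L^2$, and so $h\in L^1$.

Dominated convergence now shows that $y^2p'(y)\to-\|\psi\|^2/\pi$, $y\alpha(y)\to0$, and $y\beta(y)\to\langle v,\psi\rangle$ as $y\to\infty$. Thus \eqref{ODE} implies \eqref{quant}. Finally, \eqref{quant} shows that $\psi\mapsto\langle v,\psi\rangle$ is injective on $\ker J_v$.
\end{proof}

We will also need the classification of ground states from \cite{GL}. We include the short proof.

\begin{lemma}\label{L:sol}
If $w\in L^2\cap L^\infty$ is nonzero and $Dw=wC_+(|w|^2)$, then $w\in\mc Q$.
\end{lemma}

\begin{proof}
The equation shows that $w\in H^1$. The function $F=C_+(|w|^2)$ satisfies $|w|^2=2\Re F$ and $(|w|^2)'=2\Re(iF^2)$. So $F'-iF^2\in L^2_+$ has zero real part, and hence vanishes. Therefore $F=i/(x-a+i\ell)$ with $a\in\R$ and $\ell>0$. Now $w'=iFw$ and $|w|^2=2\Re F$ give $w\in\mc Q$.
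\end{proof}

For $u\in L^2$ and $\lambda\in\R$, write $u_\lambda(y)=e^{-i\lambda y}u(y)$. Observe that
\begin{equation}\label{Gal}
e^{-i\lambda y}(L_u-\lambda)e^{i\lambda y}=L_{u_\lambda}.
\end{equation}

\begin{proposition}[Lax operator]\label{P:Lax}
For $u\in L^2$, the operator $L_u$ is self-adjoint on
\[
\Dom(L_u)=\{f\in L^2\cap L^\infty:\ Df-\sigma V_uf\in L^2\},
\]
and it depends continuously on $u$ in the norm resolvent sense. A real number $\lambda$ is an eigenvalue if and only if $u_\lambda$ is singular. All eigenvalues are simple, and each normalized eigenfunction $\psi$ obeys $|\langle u,\psi\rangle|^2=2\pi$. There are at most $M(u)/2\pi$ eigenvalues, and none if $\sigma=-1$.
\end{proposition}

\begin{proof}
If $f\in\Dom(L_u)$, then $f'\in L^1+L^2$, so $f$ is continuous and vanishes at infinity. Integration by parts shows that $L_u$ is symmetric.

The kernel of $R_0(z)=(D-z)^{-1}$ is bounded by $e^{-|\Im z||x-y|}$. Thus $R_0(z)$ maps $L^1+L^2$ into $L^2\cap L^\infty$. Moreover,
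\[
K(z)=C_+\ol uR_0(z)uC_+
\]
is Hilbert--Schmidt and tends to zero as $|\Im z|\to\infty$. Whenever $1-\sigma K(z)$ is invertible, the operator
\begin{equation}\label{res}
R(z)=R_0(z)+\sigma R_0(z)u\,\bigl(1-\sigma K(z)\bigr)^{-1}C_+\ol uR_0(z)
\end{equation}
maps $L^2$ into $\Dom(L_u)$ and is a right inverse of $L_u-z$. So $L_u\pm i\kappa$ are surjective for large $\kappa$. This implies that $L_u$ is densely defined and self-adjoint. Continuity in $u$ can be read off from \eqref{res}.

The remaining claims follow from \eqref{Gal}, Proposition~\ref{P:unif}, Lemma~\ref{L:zero}, and Bessel's inequality.
\end{proof}

For $f\in L^1\cap L^2$ and $\lambda$ not an eigenvalue of $L_u$, we define the distorted Fourier transform
\[
[\mc F_uf](\lambda)=\frac1{\sqrt{2\pi}}\int e^{-i\lambda y}\,\ol{n_{u_\lambda}(y)}\,f(y)\,dy.
\]

\begin{proposition}\label{P:FT}
The map $\mc F_u$ extends to a partial isometry of $L^2$ onto $L^2$, whose kernel is the span of the eigenfunctions of $L_u$. It satisfies $\mc F_u\,g(L_u)=g(\lambda)\mc F_u$ for bounded Borel functions $g$, and
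\begin{equation}\label{wave}
\mc F_u^*\mc F=\slim_{\tau\to+\infty}e^{i\tau L_u}e^{-i\tau D}.
\end{equation}
If $u_k\to u$ in $L^2$, then $\mc F_{u_k}f\rightharpoonup\mc F_uf$ for every $f\in L^2$. This convergence is strong when $f\perp\ker\mc F_u$.
\end{proposition}

\begin{proof}
For $\Im z<0$, we have $R_0(z)f(x)=-i\int_x^\infty e^{iz(x-y)}f(y)\,dy$. By dominated convergence, $K(z)$ extends continuously in Hilbert--Schmidt norm to $\Im z\le0$. If $g=\sigma K(\lambda-i0)g$ with $g\ne0$, then $e^{-i\lambda y}R_0(\lambda-i0)(ug)$ is a nonzero element of $\ker J_{u_\lambda}$. Hence $1-\sigma K(\lambda-i0)$ is invertible when $\lambda$ is not an eigenvalue.

Let $f\in L^1\cap L^2$. By \eqref{res}, locally uniformly away from the eigenvalues,
\[
\lim_{\eta\downarrow0}\langle f,R(\lambda-i\eta)f\rangle=\langle f_\lambda,\phi\rangle,\qtq{where}\phi=J_{u_\lambda}^{-1}(f_\lambda,0).
\]
Two applications of \eqref{Green}, together with $|n_{u_\lambda}(-\infty)|=1$, give
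\[
-2\Im\langle f_\lambda,\phi\rangle=|\phi(-\infty)|^2=|\langle n_{u_\lambda},f_\lambda\rangle|^2=2\pi|\mc F_uf(\lambda)|^2.
\]
By Stone's formula, $\|1_B(L_u)f\|^2=\int_B|\mc F_uf|^2\,d\lambda$ for every Borel set $B$ containing no eigenvalue. So $\mc F_u$ extends to a partial isometry with the stated kernel. The same identity shows that $\mc F_u1_B(L_u)f$ is supported in $B$, which gives the intertwining relation.

Now let $\wh f\in C_c^\infty$ be supported away from the eigenvalues. As $\tau\to+\infty$,
\[
e^{i\tau\lambda}[\mc F_ue^{-i\tau D}f](\lambda)=\frac1{\sqrt{2\pi}}\int e^{-i\lambda y}\,\ol{n_{u_\lambda}(y+\tau)}\,f(y)\,dy\to\wh f(\lambda)
\]
boundedly on the support of $\wh f$. Thus $\langle\mc F_u^*\wh f,e^{i\tau L_u}e^{-i\tau D}f\rangle\to\|f\|^2$. Since $\|\mc F_u^*\wh f\|\le\|f\|$, this proves \eqref{wave}. It follows that $\mc F_u^*$ is an isometry, so $\mc F_u$ is onto.

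Finally, let $u_k\to u$. For $f\in L^1\cap L^2$, continuity of the Jost function shows that $\mc F_{u_k}f\to\mc F_uf$ locally uniformly away from the eigenvalues of $L_u$. As $\|\mc F_{u_k}\|\le1$, weak convergence follows for all $f\in L^2$. It is strong whenever $\|\mc F_uf\|=\|f\|$.
\end{proof}

\section{Explicit formula}\label{S:3}

For $q\in L^2$ and $t\ne0$, we define
\[
H=x+2tL_q:=2t\,\mc M_t^*L_{\mc M_tq}\mc M_t\qtq{and}H_0=x+2tD.
\]
When $q$ is bounded, \eqref{Dollard} shows that $H$ is the bounded perturbation $H_0-2t\sigma V_q$ of $H_0$, and that Schwartz space is a core for it. In general, $N(t,q)$ is the number of eigenvalues of $L_{\mc M_tq}$, also when $t=\infty$. Clearly $N(0,q)=0$.

For either sign of $\sigma$ and all $t>0$, we now \emph{define}
\begin{equation}\label{Udef}
U(t,q):=\mc M_t\mc D_t\,\mc F_{\mc M_tq}\,\mc M_t,\qquad U(0,q):=1,\qquad S(t)q:=U(t,q)q.
\end{equation}
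The potential $v_{t,x}=e^{i(x-y)^2/4t}q$ is a unimodular constant times $(\mc M_tq)_{x/2t}$. Writing $n_{t,x}=n_{v_{t,x}}$, we therefore have
\begin{equation}\label{Uker}
[U(t,q)f](x)=\frac1{\sqrt{4\pi it}}\int e^{i(x-y)^2/4t}\,\ol{n_{t,x}(y)}\,f(y)\,dy\qtq{for}f\in L^1\cap L^2.
\end{equation}
Thus $S(t)$ is the map described in Theorem~\ref{t:EF}. Propositions~\ref{P:Lax} and~\ref{P:FT} show that \eqref{mass} holds, that $U(t,q)$ is unitary precisely when $N(t,q)=0$, and that
\begin{equation}\label{Uwave}
U(t,q)^*e^{it\Delta}=\slim_{\tau\to+\infty}e^{i\tau H}e^{-i\tau H_0}.
\end{equation}

It remains to connect $S$ with \eqref{CCM}. As in \cite{KLV}, we use the antisymmetric operator
\[
\mc P=i\partial^2+2\sigma q\,\partial C_+\ol q,
\]
in terms of which \eqref{CCM} reads $\partial_tq=\mc Pq$. The Lax equation $\partial_tL_q=[\mc P,L_q]$ does not require chirality, as observed in \cite{KKK}. Indeed, with $\rho=|q|^2$, direct computation gives
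\[
[\mc P,L_q]=-i\sigma\bigl(q''C_+\ol q-qC_+\ol q''\bigr)-2qC_+\rho'C_+\ol q.
\]
This equals $\partial_tL_q$ because $C_+\rho'C_+=\rho'_+C_++C_+\rho'_-$, where $\rho_\pm=C_\pm\rho$.

Given a smooth solution $q(t)$, the equation $\partial_t\psi=\mc P\psi$ has a unitary propagator $U(t)$ on $L^2(\R)$ that preserves $H^\infty$. This is proved by regularization and energy estimates exactly as in \cite[Prop.~2.3]{KLV}. That argument needs only that $\mc P$ is antisymmetric and that $[\partial^k,\mc P]$ maps $H^k$ to $L^2$. By uniqueness for this linear equation,
\begin{equation}\label{conj}
q(t)=U(t)q^0\qtq{and}L_{q(t)}=U(t)L_{q^0}U(t)^*.
\end{equation}

\begin{theorem}\label{T:smooth}
If $q$ is a smooth solution of \eqref{CCM} on $[0,t]$, then $U(t)=U(t,q^0)$. In particular, $N(t,q^0)=0$ and $q(t)=S(t)q^0$.
\end{theorem}

\begin{proof}
We first show that $U(t)^*xU(t)=H$, where $H=x+2tL_{q^0}$. For $\tau>0$,
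\[
e^{-i\tau x}\mc Pe^{i\tau x}=\mc P-2i\tau L_q-i\tau^2+2\sigma q(\partial+i\tau)1_{(-\tau,0)}(D)\ol q.
\]
Since $\|1_{(-\tau,0)}(D)\ol q\|_{\rm op}^2\le\tau M(q)/2\pi$, the last two terms are $O(\tau^2)$ in operator norm. Let $A_\tau(s)=U(s)^*e^{i\tau x}U(s)$. For Schwartz $\psi$, \eqref{conj} then gives
\[
A_\tau(t)\psi=e^{i\tau x}\psi+2i\tau\int_0^tA_\tau(s)L_{q^0}\psi\,ds+O(\tau^2).
\]
Differentiating at $\tau=0$, we see that the self-adjoint operator $U(t)^*xU(t)$ agrees with $H$ on a core for $H$. Hence the two are equal.

Combining this with \eqref{Dollard}, we get
\begin{equation}\label{3.6}
e^{i\tau H}e^{-i\tau H_0}=U(t)^*\bigl[e^{i\tau x}U(t)e^{-it\Delta}e^{-i\tau x}\bigr]e^{it\Delta}.
\end{equation}
We claim that the bracket converges strongly to the identity as $\tau\to+\infty$. Let $\wh f$ be smooth and supported in $[-\kappa,\kappa]$, and let $\tau>\kappa$. Put $f_\tau=e^{-i\tau x}f$ and $g(s)=e^{i(s-t)\Delta}f_\tau$. Differentiating $U(s)^*g(s)$ gives
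\[
\|U(t)^*f_\tau-e^{-it\Delta}f_\tau\|\le2\int_0^t\|q(s)\|_{L^\infty}\bigl\|\partial C_+\bigl(\ol{q(s)}g(s)\bigr)\bigr\|\,ds.
\]
All frequencies of $g$ are at most $\kappa-\tau<0$. So an output frequency $\xi>0$ comes only from frequencies of $\ol q$ of size at least $\xi+\tau-\kappa$. By Young's inequality,
\[
\|\partial C_+(\ol qg)\|\lesssim(\tau-\kappa)^{-1}\|q\|_{H^2}\|\wh f\|_{L^1},
\]
which proves the claim. Comparing \eqref{3.6} with \eqref{Uwave} yields $U(t)=U(t,q^0)$.
\end{proof}

\section{Well-posedness in $L^2(\R)$}\label{S:4}

We first control the Jost functions at the extremes of the parameter range. For $t\in(0,\infty]$ and $\lambda\in\R$, let $v(t,\lambda,q)=e^{-i\lambda y}\mc M_tq$.

\begin{lemma}\label{L:cpt}
Fix $q\in L^2$.
\begin{enumerate}
\item[(i)] There is $c>0$ such that $\Gamma(v(t,\lambda,\wt q))\le1/c$ whenever $\|\wt q-q\|<c$ and either $t<c$ or $|\lambda|>1/c$.
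\item[(ii)] The set $\{N=0\}$ is open in $[0,\infty]\times L^2$. If $N(t,q)=0$ for all $t\in[0,T]$, where $T\le\infty$, then $\Gamma(v(t,\lambda,\wt q))$ is bounded uniformly for $t\in(0,T]$, $\lambda\in\R$, and $\wt q$ near $q$.
\item[(iii)] As $(t,\wt q)\to(0,q)$, the functions $n_{t,x}$ associated with $\wt q$ converge in $\mc W$, uniformly in $x\in\R$, to
\[
\nu_x(y)=\exp\Bigl(-i\sigma\int_y^\infty1_{z<x}|q(z)|^2\,dz\Bigr).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We have $V_{v(t,\lambda,q)}=q\Pi\ol q$, where
\begin{equation}\label{Pi}
\Pi=\mc M_te^{-i\lambda y}C_+e^{i\lambda y}\mc M_t^*=\mc M_t1_{D>-\lambda}\mc M_t^*=e^{it\Delta}1_{y<x}e^{-it\Delta}.
\end{equation}
The last expression applies when $t<\infty$, with $x=2t\lambda$. It holds because both sides equal the spectral projection of $y-2tD$ onto $(-\infty,x)$.

Suppose that $q_k\to q$ and that either $t_k\to0$ or $|\lambda_k|\to\infty$. By \eqref{Pi}, a subsequence of the projections $\Pi_k$ converges strongly to $1_{y<x}$ for some $x\in[-\infty,\infty]$. When $t_k\to0$, we have $x=\lim2t_k\lambda_k$. By \eqref{normconv}, the operators $J_{v(t_k,\lambda_k,q_k)}$ converge in norm along this subsequence to
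\[
\psi\mapsto\bigl(D\psi-\sigma1_{y<x}|q|^2\psi,\ \psi(+\infty)\bigr).
\]
This operator is inverted by an integrating factor, and it maps $\nu_x$ to $(0,1)$. Also, $x\mapsto\nu_x\in\mc W$ is continuous on $[-\infty,\infty]$. Claims (i) and (iii) follow by contradiction.

The parameters $(t,\lambda)$ not covered by (i) form a compact subset of $(0,\infty]\times\R$. As $v(t,\lambda,q)$ is jointly continuous and the regular potentials form an open set, (ii) follows.
\end{proof}

Next, consider the maximal function
\[
\mc Cf(t,x)=\sup_{r\in\mathbb Q\cup\{\infty\}}\bigl|e^{it\Delta}(1_{(-\infty,r)}f)(x)\bigr|.
\]
It satisfies
\begin{equation}\label{max}
\sup_{t>0}\|\mc Cf(t)\|+\|\mc Cf\|_{L^6_{t,x}}\lesssim\|f\|.
\end{equation}
The first bound follows from \eqref{Dollard} and the Carleson--Hunt theorem, which says that $g\mapsto\sup_r|\mc F(1_{(-\infty,r)}g)|$ is bounded on $L^2(\R)$; see \cite[Ch.~6]{Gra}. The second follows from the Strichartz estimate $\|e^{it\Delta}f\|_{L^6_{t,x}}\lesssim\|f\|$ and the Christ--Kiselev theorem \cite{CK}. The latter says that if $A:L^2\to L^p$ is bounded and $p>2$, then so is $f\mapsto\sup_r|A(1_{(-\infty,r)}f)|$.

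Given any bounded continuous family $n_{t,x}\in\mc W$, let $E[n]f$ denote the right side of \eqref{Uker}. Integrating by parts in $y$ gives
\begin{equation}\label{parts}
E[n]f(t,x)=\ol{n_{t,x}(+\infty)}\,e^{it\Delta}f(x)-\int\ol{n_{t,x}'(r)}\,e^{it\Delta}(1_{(-\infty,r)}f)(x)\,dr.
\end{equation}
Hence $|E[n]f|\le\|n_{t,x}\|_{\mc W}\,\mc Cf$. By \eqref{max}, $E[n]$ extends to all $f\in L^2$, with
\begin{equation}\label{Ebd}
\sup_t\|E[n]f(t)\|+\|E[n]f\|_{L^6_{t,x}}\lesssim\sup_{t,x}\|n_{t,x}\|_{\mc W}\,\|f\|.
\end{equation}

\begin{proposition}\label{P:cont}
Let $(t_k,q_k)\to(t,q)$ in $[0,\infty)\times L^2$. Then $U(t_k,q_k)\to U(t,q)$ weakly and $S(t_k)q_k\rightharpoonup S(t)q$. If $N(t,q)=0$, then both limits hold strongly.
\end{proposition}

\begin{proof}
As $\|U\|_{\rm op}\le1$, it suffices to treat $U$. For $t>0$, the claims follow from \eqref{Udef} and Proposition~\ref{P:FT}.

Let $t=0$ and $f\in L^1\cap L^2$. We may assume that $t_k>0$. By Lemma~\ref{L:cpt}(iii) and \eqref{Ebd}, $\|U(t_k,q_k)f-E[\nu]f(t_k)\|\to0$. Since $|\nu_x'(r)|=1_{r<x}|q(r)|^2$, identity \eqref{parts} and Minkowski's inequality give
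\[
\|E[\nu]f(t_k)-e^{it_k\Delta}f\|\le\int|q(r)|^2\,\bigl\|1_{(r,\infty)}e^{it_k\Delta}(1_{(-\infty,r)}f)\bigr\|\,dr.
\]
This tends to zero by dominated convergence. Thus $U(t_k,q_k)f\to f$.
\end{proof}

\begin{definition}
Let $\mc B\subset L^2$ be bounded, open, and convex, and let $0<T\le\infty$. The pair $(\mc B,T)$ is \emph{tame} if $\Gamma(v(t,\lambda,q))$ is bounded uniformly for $q\in\mc B$, $t\in(0,T]$, and $\lambda\in\R$.
\end{definition}

By Proposition~\ref{P:unif}, $(B_M,\infty)$ is tame when $M<M_*$. By Lemma~\ref{L:cpt}, $T(q)>0$ for every $q\in L^2$, and $(\mc B,T)$ is tame if $0<T<T(q)$ and $\mc B$ is a small enough ball about $q$.

\begin{proposition}\label{P:C2}
If $(\mc B,T)$ is tame, then $S:\mc B\to Y_T$ is bounded and twice continuously differentiable over $\R$, with bounded first and second derivatives.
\end{proposition}

\begin{proof}
The map $q\mapsto(J_{v_{t,x}})_{t,x}$ is a continuous quadratic polynomial, with values in the Banach space of bounded continuous operator-valued functions of $(t,x)$. By tameness, the inverses are uniformly bounded on $\mc B$. Differentiating the inverse, we see that $q\mapsto n[q]:=(n_{t,x})_{t,x}$ is smooth, with each derivative bounded on $\mc B$ in the norm $\sup_{t,x}\|\cdot\|_{\mc W}$.

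Now $S(\cdot)q=E[n[q]]q$, and $E$ is a bounded real-bilinear map by \eqref{Ebd}. Continuity in time follows from Proposition~\ref{P:cont}. It is inherited by the derivatives, which are uniform limits of difference quotients.
\end{proof}

\begin{lemma}\label{L:life}
For $q^0\in H^\infty$, the maximal forward lifespan of the smooth solution of \eqref{CCM} is $[0,T(q^0))$.
\end{lemma}

\begin{proof}
Let the lifespan be $[0,T)$. Theorem~\ref{T:smooth} gives $T\le T(q^0)$. If $T<T(q^0)$, choose a tame pair $(\mc B,T)$ with $q^0\in\mc B$. Small translates of $q^0$ lie in $\mc B$, so Proposition~\ref{P:C2} gives
\[
\|q(t,\cdot+y)-q(t)\|\lesssim\|q^0(\cdot+y)-q^0\|\qtq{for $t<T$ and small $y$.}
\]
Dividing by $|y|$ and sending $y\to0$, we see that $q(t)$ is bounded in $H^1$ on $[0,T)$. This contradicts maximality.
\end{proof}

Let $q^0\in L^2$ and $T<T(q^0)$. By Lemmas~\ref{L:cpt} and~\ref{L:life}, smooth data converging to $q^0$ eventually generate solutions on $[0,T]$. By Theorem~\ref{T:smooth} and Proposition~\ref{P:C2}, these solutions converge in $Y_T$ to $S(t)q^0$. Passing to the limit in \eqref{conj} with the help of Propositions~\ref{P:Lax} and~\ref{P:cont}, we obtain
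\begin{equation}\label{conj2}
L_{S(t)q^0}=U(t,q^0)L_{q^0}U(t,q^0)^*\qtq{for}0\le t<T(q^0).
\end{equation}

Scattering is now easy to see. Put $\Phi(u)=\mc F_uu$, so that $S(t)=\mc M_t\mc D_t\Phi\mc M_t$. If $N(\infty,q^0)=0$, then $\Phi(\mc M_tq^0)\to\Phi(q^0)$ as $t\to\infty$, by Proposition~\ref{P:FT}. Also, $\|\mc M_t\mc D_t\wh f-e^{it\Delta}f\|=\|f-\mc M_tf\|\to0$ for each $f\in L^2$. Hence
\begin{equation}\label{scat}
N(\infty,q^0)=0\implies\|S(t)q^0-e^{it\Delta}q^+\|\to0,\qtq{where}\wh{q^+}=\Phi(q^0).
\end{equation}
For chiral defocusing data, a description of $q^+$ through the distorted Fourier transform was found in \cite{Chen}.

\begin{proof}[Proof of Theorem~\ref{t:sub}]
The pair $(B_M,\infty)$ is tame, so $N\equiv0$ on $B_M$. Global existence follows from Lemma~\ref{L:life}, and \eqref{Lip} from Proposition~\ref{P:C2}. The maps $S(t)$ form a group on $B_M$, because they do so on smooth data. Dispersive decay follows from \eqref{Uker} and Proposition~\ref{P:unif}, and scattering from \eqref{scat}.

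Applying \eqref{Lip} forward and backward in time gives $\|q(t)-\wt q(t)\|\approx_M\|q^0-\wt q^{\,0}\|$. Sending $t\to\infty$ shows that $q^0\mapsto q^+$ is bi-Lipschitz; it also preserves mass.

To see that this map is onto, fix $w\in B_M$. The map $\Phi$ commutes with constant phases and, like $\mc F$, turns an $L^2$-normalized dilation into its inverse. Thus $\mc D_t\Phi(\Theta\mc D_tw)=\Phi(\Theta w)$. As $\mc M_t\Theta\mc M_t=\Theta$, it follows that
\[
S(-t)\mc M_t\mc D_tw=\Theta\mc M_t\Phi(\Theta w)\to\Theta\Phi(\Theta w)=:q^0\qtq{as}t\to\infty.
\]
By \eqref{Lip}, $\|S(t)q^0-\mc M_t\mc D_tw\|\to0$. Hence $\wh{q^+}=w$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{t:large} and~\ref{t:EF}]
The map $S$ of \eqref{Udef} is given by \eqref{EF} and obeys \eqref{mass}. It is weakly continuous by Proposition~\ref{P:cont}, and it agrees with smooth solutions by Theorem~\ref{T:smooth}. Theorem~\ref{t:gen}, proved in the next section, and Lemma~\ref{L:life} show that smooth data with global solutions are dense in $L^2$. This gives uniqueness of the extension.

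Next, let $q\in L^2_+\cap H^\infty$ and $f\in C_-L^2$. For $\tau\ge0$, the function $e^{-i\tau H_0}f$ lies in $C_-L^2$, where $V_q$ vanishes. Thus $e^{-i\tau H}f=e^{-i\tau H_0}f$, and \eqref{Uwave} gives $U(t,q)^*e^{it\Delta}f=f$. Therefore $\langle e^{it\Delta}f,S(t)q\rangle=\langle f,q\rangle=0$, and so $S(t)q\in L^2_+$. Weak continuity extends this to all $q\in L^2_+$.

Claim (i) follows from Lemma~\ref{L:cpt} and Propositions~\ref{P:cont} and~\ref{P:C2}. The first part of (ii) is Lemma~\ref{L:life}. If $T(q)<\infty$, then $N(T(q),q)\ge1$ by openness. By \eqref{mass}, the weak limit of $S(t)q$ as $t\uparrow T(q)$ has mass less than $M(q)$, so there is no strong limit.

For (iii), let $M(q)=2\pi$ and $N(t,q)\ge1$ for some $t\in(0,\infty)$. Then some $v=v_{t,x}$ is singular. By \eqref{quant} and the case of equality in Cauchy--Schwarz, $v$ spans $\ker J_v$. Lemma~\ref{L:sol} gives $v\in\mc Q$, so $q$ has the stated form. If $q$ were chiral, then $\Pi v=v$, with $\Pi$ as in \eqref{Pi}. Thus $e^{-it\Delta}v$ would vanish on $(x,\infty)$, which is impossible for a nonzero element of $L^2_+$.
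\end{proof}

\section{Generic global existence}\label{S:5}

Throughout this section, $\sigma=1$ and $\mc X$ denotes either $L^2$ or $L^2_+$. We use the parameter $s=1/t$ and write $\theta(y)=sy^2/4-\lambda y$, so that $v(t,\lambda,q)=e^{i\theta}q$.

\begin{lemma}[Transversality]\label{L:trans}
Let $q\in\mc X$ be a Schwartz function and let $s\ge0$, with $s>0$ if $\mc X=L^2_+$. Suppose that $v=e^{i\theta}q$ is singular. Then there is a smooth map $G$ from an $L^2$-neighborhood of $v$ to $\R\times\C$ that vanishes at every singular potential and for which $dG(v)$ maps $e^{i\theta}\mc X$ onto $\R\times\C$.
\end{lemma}

\begin{proof}
Let $\mc W_0=\{\phi\in\mc W:\phi(\pm\infty)=0\}$. The operator $D:\mc W_0\to L^1$ has index $-1$, and hence so does $L_v$. By Lemma~\ref{L:zero}, the kernel of $L_v$ in $\mc W_0$ is spanned by one function $\psi$. The annihilator of its range in $L^\infty$ is therefore two-dimensional. It consists of solutions $f\in\mc W$ of $L_vf=0$, and it contains $\psi$ by \eqref{Green}. Complete $\psi$ to a basis $\psi,n$. Then $n(-\infty)\ne0$, since otherwise $n\in\mc W_0$.

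Choose $\rho_1,\rho_2\in L^1$ dual to $\psi,n$. For $w$ near $v$, consider the map
\[
\mc W_0\times\C^2\to L^1\times\C,\qquad(\phi,c_1,c_2)\mapsto\bigl(L_w\phi-c_1\rho_1-c_2\rho_2,\ \langle\rho_1,\phi\rangle\bigr).
\]
It has index zero. It is injective when $w=v$, as one sees by pairing the first component with $\psi$ and $n$. So it is invertible for all $w$ near $v$. Let $(\phi(w),c_1(w),c_2(w))$ be the preimage of $(0,1)$, and set $G=(\Re c_1,c_2)$. If $w$ is singular, then injectivity allows us to normalize an element of $\ker J_w$ by $\langle\rho_1,\phi\rangle=1$. Hence $G(w)=0$.

Differentiating in the direction $\delta$ and pairing with $\psi$ and $n$, we find
\[
dG(v)\delta=-\bigl(\langle\psi,\dot V\psi\rangle,\ \langle n,\dot V\psi\rangle\bigr),\qtq{where}\dot V=\delta C_+\ol v+vC_+\ol\delta.
\]
Suppose this map is not onto. Then there is $f=a\psi+bn$, with $(a,b)\in\R\times\C$ nonzero, such that $\Re\langle f,\dot V\psi\rangle=0$ for all $\delta\in e^{i\theta}\mc X$. Since $e^{i\theta}\mc X$ is a complex subspace, this means
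\begin{equation}\label{annih}
\int\delta Z\,dy=0\qtq{for all}\delta\in e^{i\theta}\mc X,\qtq{where}Z=\ol fC_+(\ol v\psi)+\ol\psi C_+(\ol vf)\in L^2.
\end{equation}

Fix a nonzero $\chi\ge0$ in $C_c^\infty(-2,-1)$ and let $\delta_r(y)=\chi(y/r)$. We claim that $\dist(\delta_r,e^{i\theta}\mc X)\to0$ as $r\to\infty$. Only $\mc X=L^2_+$ needs proof. In that case, $e^{i\theta}\mc X$ is the range of the projection \eqref{Pi}, and for $r>|x|$,
\[
\|(1-\Pi)\delta_r\|=\|1_{y>x}(e^{-it\Delta}-1)\delta_r\|\le t\|\delta_r''\|\to0.
\]
Thus \eqref{annih} implies $\int\delta_rZ\to0$.

On the other hand, $v$ is a Schwartz function, so $\psi$ and $f-f(-\infty)$ decay rapidly as $y\to-\infty$. Consequently,
\[
\int\delta_rZ=\ol{f(-\infty)}\int(C_-\chi)(y/r)\,\ol v\psi\,dy+o(1)\to\ol{f(-\infty)}\,(C_-\chi)(0)\,\langle v,\psi\rangle.
\]
Here $(C_-\chi)(0)=-\frac1{2\pi i}\int\chi(y)\frac{dy}y\ne0$, and $\langle v,\psi\rangle\ne0$ by \eqref{quant}. So $f(-\infty)=0$, which forces $b=0$.

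Taking $\delta=v$ in \eqref{annih} now gives $2a\|C_+(\ol v\psi)\|^2=0$. As $\psi$ is not constant, $C_+(\ol v\psi)\ne0$. Hence $a=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:gen}]
Take $T=\infty$ if $\mc X=L^2$, and any finite $T$ if $\mc X=L^2_+$. By Lemma~\ref{L:cpt}, the set
\[
\mc G_T=\{q\in\mc X:N(t,q)=0\text{ for all }t\in[0,T]\}
\]
is open. We will show that every Schwartz function $q\in\mc X$ lies in its closure. The theorem then follows from time reversal, \eqref{scat}, and Baire's theorem.

By Lemma~\ref{L:cpt}(i), there is a compact set $K\subset[1/T,\infty)\times\R$ that contains every pair $(s,\lambda)$ with $s\ge1/T$ for which $e^{i\theta}\wt q$ is singular, provided $\wt q$ is near $q$. Let $K_0\subset K$ be the compact set of such pairs for $q$ itself.

At each point of $K_0$, Lemma~\ref{L:trans} provides a map $G$ and, by density, three Schwartz functions in $\mc X$ along which $\wt q\mapsto G(e^{i\theta}\wt q)$ has rank three at $q$. This rank condition persists for nearby $(s,\lambda)$. By compactness, we find finitely many open sets $O_i\subset\R^2$ covering $K_0$, maps $G_i$, a finite-dimensional real space $\mc E\subset\mc X$ of Schwartz functions, and $\eta>0$ such that each
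\[
O_i\times\{e\in\mc E:\|e\|<\eta\}\ni(s,\lambda,e)\mapsto G_i\bigl(e^{i\theta}(q+e)\bigr)\in\R\times\C
\]
is a $C^1$ submersion. Its zero set is a $C^1$ manifold of dimension $\dim\mc E-1$, so its projection to $\mc E$ has measure zero.

After decreasing $\eta$, the potential $e^{i\theta}(q+e)$ is regular for all $(s,\lambda)$ in the compact set $K\setminus\bigcup O_i$. Hence $q+e\in\mc G_T$ for almost every $e\in\mc E$ with $\|e\|<\eta$.
\end{proof}

\section{Soliton resolution}\label{S:6}

In this section, $\sigma=1$. The following lemma identifies the profile of a concentrating bubble.

\begin{lemma}\label{L:bubble}
Let $w_k$ be bounded in $L^2$, let $\|b_k\|=1$, and let $I$ be a bounded open interval containing the point $a$. Assume the following.
\begin{enumerate}
\item[(a)] The measures $|b_k|^2dx$ converge weakly to the point mass at $a$.
\item[(b)] $\|w_k-\sqrt{2\pi}\,b_k\|_{L^2(I_k)}\to0$ for any intervals $I_k\subset I$ with $|I_k|\to0$.
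\item[(c)] For each $\eps>0$, there are $f_k\in\Dom(L_{w_k})$ with $\|f_k-b_k\|\le\eps$ and $\sup_k\|L_{w_k}f_k\|<\infty$.
\end{enumerate}
Then $\dist_{L^2}(\sqrt{2\pi}\,b_k,\mc Q)\to0$.
\end{lemma}

\begin{proof}
It suffices to prove this along a subsequence. Fix $\chi\in C_c^\infty(I)$ with $0\le\chi\le1$ and $\chi=1$ near $a$. The commutator $[C_+,\chi]$ has a bounded kernel, so $[L_{w_k},\chi]$ is uniformly bounded on $L^2$.

For fixed $\eps<1$, the functions $\chi f_k$ therefore satisfy $\sup_k\|L_{w_k}(\chi f_k)\|<\infty$. By (a), they also satisfy $\limsup\|\chi f_k-b_k\|\le\eps$, and hence $\|\chi f_k\|_{L^\infty}\to\infty$. Letting $\eps\to0$ slowly with $k$, we obtain $g_k\in\Dom(L_{w_k})$, supported in $\operatorname{supp}\chi$, such that
\[
\|g_k-b_k\|\to0,\qquad\ell_k:=\|g_k\|_{L^\infty}^{-2}\to0,\qquad\ell_k\|L_{w_k}g_k\|\to0.
\]

Let $|g_k|$ attain its maximum at $x_k$. Put $\wt g_k(x)=\ell_k^{1/2}g_k(x_k+\ell_kx)$ and define $\wt w_k$ in the same way. Then $|\wt g_k(0)|=\|\wt g_k\|_{L^\infty}=1$ and
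\begin{equation}\label{approx}
\|D\wt g_k-\wt w_kC_+(\ol{\wt w_k}\,\wt g_k)\|\to0.
\end{equation}
By (b), $\wt w_k-\sqrt{2\pi}\,\wt g_k\to0$ in $L^2_{\rm loc}$. Thus, uniformly over subintervals $I'$ of a fixed bounded set,
\[
\int_{I'}|\wt g_k'|\le\|\wt w_k\|_{L^2(I')}\|w_k\|+o(1)\lesssim|I'|^{1/2}+o(1).
\]
By the Arzel\`a--Ascoli theorem, a subsequence of $\wt g_k$ converges locally uniformly to some $g\in L^2\cap L^\infty$ with $|g(0)|=1$.

Put $w=\sqrt{2\pi}\,g$. Then $\wt w_k\to w$ in $L^2_{\rm loc}$ and $\ol{\wt w_k}\,\wt g_k\rightharpoonup\ol wg$ in $L^2$. Passing to the limit in \eqref{approx} gives $Dw=wC_+(|w|^2)$. By Lemma~\ref{L:sol}, $w\in\mc Q$. In particular, $\|g\|=1=\lim\|\wt g_k\|$, so $\wt g_k\to g$ in $L^2$. As $\mc Q$ is invariant under translations and dilations, the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:res}]
All limits below are as $t\uparrow T$, and $o(1)$ terms between functions are measured in $L^2$. Let $u_t=\mc M_tq^0$, so that $u_t\to u_T$. Let $\lambda_1<\dots<\lambda_N$ be the eigenvalues of $L_{u_T}$; when $T<\infty$, we have $x_j=2T\lambda_j$. Choose normalized eigenfunctions $\psi_j$ with $\langle\psi_j,u_T\rangle=\sqrt{2\pi}$, and set
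\[
e_j=\mc M_T^*\psi_j\qtq{and}b_j(t)=U(t,q^0)e_j=\mc M_t\mc D_t\mc F_{u_t}\psi_j+o(1).
\]
As $U(t,q^0)$ is unitary for $t<T$, the $b_j(t)$ are unit vectors.

The function $u_T-\sqrt{2\pi}\sum\psi_j$ is orthogonal to $\ker\mc F_{u_T}$. Hence Proposition~\ref{P:FT} gives
\begin{equation}\label{decomp}
q(t)=\mc M_t\mc D_t\Phi(u_T)+\sqrt{2\pi}\sum_jb_j(t)+o(1).
\end{equation}
The first term is $S(T)q^0+o(1)$ if $T<\infty$. If $T=\infty$, it is $e^{it\Delta}q^++o(1)$, with $\wh{q^+}=\Phi(q^0)$. Moreover, by norm resolvent continuity, every $g\in C_0(\R)$ satisfies
\begin{equation}\label{conc}
\int g\bigl(\tfrac x{2t}\bigr)|b_j(t,x)|^2\,dx=\langle\psi_j,g(L_{u_t})\psi_j\rangle+o(1)\to g(\lambda_j).
\end{equation}

Fix $j$. Put $\mu=0$ if $T<\infty$ and $\mu=\lambda_j$ if $T=\infty$. Define the unitary map
\[
\Lambda_tf(\xi)=\sqrt{2t}\,e^{-2it\mu\xi}f(2t\xi).
\]
We apply Lemma~\ref{L:bubble}, along any sequence $t\uparrow T$, to $w=\Lambda_tq(t)$ and $b=\Lambda_tb_j(t)$. We take $a=\lambda_j$ and choose $I$ so that its closure contains no other eigenvalue.

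Hypothesis (a) is \eqref{conc}. By \eqref{decomp} and \eqref{conc}, on $I$ we have $|w-\sqrt{2\pi}\,b|\le|\Phi(u_T)|$ up to an error that is $o(1)$ in $L^2(I)$. This gives (b). For (c), we use \eqref{Gal} and \eqref{conj2} to write
\[
L_w\,\Lambda_tU(t,q^0)=2t\,\Lambda_tU(t,q^0)\,(L_{q^0}-\mu).
\]
If $T=\infty$, this shows that $L_wb=0$. If $T<\infty$, we choose $e\in\Dom(L_{q^0})$ with $\|e-e_j\|\le\eps$ and take $f=\Lambda_tU(t,q^0)e$.

We conclude that $\sqrt{2\pi}\,b_j(t)=e^{i\mu x}Q_j(t)+o(1)$ for some $Q_j(t)\in\mc Q$. Finally, \eqref{conc} forces $\ell_j(t)/t\to0$ and $a_j(t)/2t\to\lambda_j$. Together with \eqref{decomp}, this proves the theorem.
\end{proof}

\section{Well-posedness at finite depth}\label{S:7}

Equation \eqref{INLS} can be written as
\[
\partial_tq=\mc Pq+F(q),\qtq{where}F(q)=-i\,(m*|q|^2)\,q
\]
and convolution with $m$ is the Fourier multiplier with symbol $\gamma-\sigma(\xi\coth(h\xi)-|\xi|)$. This symbol is real and even, and it is a constant plus an $H^1$ function. So $m$ is a finite real measure. On the time interval $[0,\tau]$, H\"older's inequality gives
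\begin{equation}\label{cubic}
\|F(q)-F(\wt q)\|_{L^1_tL^2_x}\lesssim\tau^{1/2}\bigl(\|q\|_{L^6_{t,x}}+\|\wt q\|_{L^6_{t,x}}\bigr)^2\|q-\wt q\|_{L^6_{t,x}}.
\end{equation}

We compare \eqref{INLS} with \eqref{CCM} through Alekseev's nonlinear variation-of-constants formula. We write $dS(t)[q]$ for the derivative of $S(t)$ at $q$.

\begin{lemma}\label{L:Alek}
Let $(\mc B,T)$ be tame. There is $\tau_0\in(0,T]$, depending only on $(\mc B,T)$ and $m$, with the following property. If $\tau\le\tau_0$ and $q,\wt q$ are smooth solutions of \eqref{INLS} that remain in $\mc B$ on $[0,\tau]$, then
\begin{equation}\label{7.2}
\|q-S(\cdot)q^0\|_{Y_\tau}\lesssim\tau^{1/2}\qtq{and}\|q-\wt q\|_{Y_\tau}\lesssim\|q^0-\wt q^{\,0}\|.
\end{equation}
The implicit constants also depend only on $(\mc B,T)$ and $m$.
\end{lemma}

\begin{proof}
Fix $t\le\tau$ and let $g(s)=S(t-s)q(s)$ for $0\le s\le t$. By Lemma~\ref{L:life}, $\eps\mapsto S(\eps)q(s)$ is a smooth solution of \eqref{CCM}. Therefore
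\[
g(s)=S(t-s-\eps)S(\eps)q(s)\qtq{and}q(s+\eps)-S(\eps)q(s)=\eps F(q(s))+o(\eps)
\]
in $L^2$, as $\eps\downarrow0$. By Proposition~\ref{P:C2}, the continuous function $g$ has right derivative $dS(t-s)[q(s)]F(q(s))$, and this is continuous in $s$. Hence
\begin{equation}\label{Alek}
q(t)=S(t)q^0+\int_0^tdS(t-s)[q(s)]\,F(q(s))\,ds.
\end{equation}

By Minkowski's inequality, Proposition~\ref{P:C2}, and \eqref{cubic},
\[
\|q-S(\cdot)q^0\|_{Y_\tau}\lesssim\tau^{1/2}\|q\|_{L^6_{t,x}}^3.
\]
As $S$ is bounded on $\mc B$, a continuity argument gives $\|q\|_{Y_\tau}\lesssim1$ for $\tau\le\tau_0$, provided $\tau_0$ is small. This proves the first estimate.

Since $\mc B$ is convex, both $S$ and $dS$ are Lipschitz on $\mc B$. Subtracting the identities \eqref{Alek} for $q$ and $\wt q$, we find
\begin{align*}
\|q-\wt q\|_{Y_\tau}&\lesssim\|q^0-\wt q^{\,0}\|+\|F(q)-F(\wt q)\|_{L^1_tL^2_x}+\|q-\wt q\|_{L^\infty_tL^2_x}\|F(q)\|_{L^1_tL^2_x}\\
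&\lesssim\|q^0-\wt q^{\,0}\|+\tau^{1/2}\|q-\wt q\|_{Y_\tau}.
\end{align*}
Decreasing $\tau_0$ if necessary, we obtain the second estimate.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:INLS}]
First let $M<M_*$ and $\mc B=B_M$. By conservation of mass, smooth solutions that start in $B_M$ remain there. Iterating Lemma~\ref{L:Alek} gives the Lipschitz bound on every bounded interval on which both solutions exist, with a constant depending only on $M$, $m$, and the length of the interval. Comparing a solution with its translates gives \eqref{transl}, and hence an $H^1$ bound. So smooth solutions are global, and the flow extends to $B_M$ by density.

Now let $q_*\in L^2$ be arbitrary. Choose a tame pair $(\mc B,T)$, where $\mc B$ is a ball about $q_*$ of radius $c$. By Proposition~\ref{P:cont}, there are a smaller open ball $\mc B'$ about $q_*$ and a time $\tau\le\tau_0$ such that $\|S(t)q^0-q_*\|<c/2$ for all $q^0\in\mc B'$ and $t\in[0,\tau]$.

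Decrease $\tau$ so that the first bound in \eqref{7.2} is less than $c/4$. A continuity argument then shows that smooth solutions starting in $\mc B'$ stay in $\mc B$ for as long as they exist in $[0,\tau]$. Applying the second bound in \eqref{7.2} to small translates controls their $H^1$ norms, so they exist on all of $[0,\tau]$. The same bound shows that the data-to-solution map extends to a Lipschitz map $\mc B'\to Y_\tau$.
\end{proof}

\end{document}
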